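\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate,tikz}
\usepackage{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\SF}{\mathscr F}
\newcommand{\SN}{\mathscr N}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\Om}{\Omega}
\newcommand{\ls}{\lesssim}

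\title{Scale-invariant mixed-norm estimates for the X-ray transform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 44A12; Secondary 42B25, 35Q49.}
\keywords{X-ray transform, Drury--Christ conjecture, Kakeya maximal function, transport equation.}

\begin{document}

\begin{abstract}
We prove that a local mixed-norm estimate for the X-ray transform, with an arbitrarily small loss of derivatives at one point of the critical line, implies the global scale-invariant estimate at every smaller exponent. As a consequence, the mixed-norm conjecture of Drury and Christ is equivalent to the Kakeya maximal conjecture in each dimension $n\ge3$. In $\R^3$, the conjecture was known for $p\le2$. We obtain the range $p<5/2$ from a theorem of Wolff, and the full range $p<3$ from the recently announced local smoothing theorem. The proof adapts the near-far decomposition of Hadama and Toyoshima. We also deduce new Strichartz estimates for the free transport equation.
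\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The subject of this paper is the mixed-norm problem for the X-ray transform.
This transform records the integrals of a function $f$ on $\R^n$ over lines:
\[
Xf(\omega,y):=\int_\R f(y+s\omega)\,ds,\qquad \omega\in S^{n-1},\quad y\in\omega^\perp .
\]
The problem is to decide when
\begin{equation}\label{eq:X}
\|Xf\|_{L^q_\omega(L^r_y)}\ls\|f\|_{L^p(\R^n)}.
\end{equation}
Standard examples show that we need $1\le p<n$, $n/p-(n-1)/r=1$, and $q\le(n-1)p'$.
Since the sphere has finite measure, only the largest $q$ matters. We are thus led to the \emph{critical line}
\begin{equation}\label{eq:line}
\frac1q=\frac1{(n-1)p'},\qquad \frac1{r'}=\frac{n}{(n-1)p'}.
\end{equation}

\begin{conjecture}[Drury \cite{Drury}, Christ \cite{Christ}]\label{conj}
The estimate \eqref{eq:X} holds on the line \eqref{eq:line} for all $1\le p<n$.
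\end{conjecture}

The case $p=1$ is Fubini's theorem, and the case $n=2$ is due to D.~Oberlin and Stein \cite{OS}.
For $n\ge3$, Drury \cite{Drury} proved the conjecture for $p<(n+1)/2$, and Christ \cite{Christ} reached $p=(n+1)/2$.
To our knowledge, \eqref{eq:X} has not been proved on the critical line for any larger $p$.

Larger exponents are tied to the Kakeya problem.
For $0<\delta<1$, let $f^*_\delta(\omega)$ be the supremum of the averages of $|f|$ over tubes of length $1$ and radius $\delta$ parallel to $\omega$.
The Kakeya maximal conjecture states that
\begin{equation}\label{eq:Kakeya}
\|f_\delta^*\|_{L^n(S^{n-1})}\le C_\ep\delta^{-\ep}\|f\|_{L^n(\R^n)}\qquad\text{for every }\ep>0.
\end{equation}
It is well known that Conjecture \ref{conj} implies \eqref{eq:Kakeya}.
In the other direction, Kakeya methods usually give estimates that are local and lose derivatives.
For instance, Wolff \cite{Wolff98} proved that, for every $\ep>0$ and every $f$ supported in the unit ball of $\R^3$,
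\begin{equation}\label{eq:Wolff}
\|Xf\|_{L^{10/3}_\omega(L^{10}_y)}\le C_\ep\|f\|_{W^{\ep,5/2}(\R^3)}.
\end{equation}
These exponents satisfy \eqref{eq:line}.
One can remove the loss by interpolating with the $L^2$ smoothing estimate for $X$, but this moves the exponents off the critical line.
On that line, \eqref{eq:X} is invariant under all affine maps of $\R^n$. In particular, there is no smallest scale against which a loss could be measured.

We show that the loss can nevertheless be removed without leaving the line.

\subsection{Setting and main result}
The following conventions are in force from now on.
\begin{itemize}
\item We assume $n\ge3$ and write $d:=n-1$.
\item Given $p\in[1,n]$, the exponents $q$ and $r$ are defined by \eqref{eq:line}. In the same way, $p_0$ determines $q_0$ and $r_0$, and so on. Note that $1/q+1/r=1/p$, so $q,r\ge p$.
\item The function $\psi_\delta$ is the indicator of the ball of radius $\delta$ about $0\in\R^n$, normalized to have integral one.
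\end{itemize}

Our only hypothesis is a local bound at a single exponent $p_0$.

\begin{assumption}[Local estimate with loss]\label{ass}
For every $\ep>0$ there is $C_\ep$ such that
\begin{equation}\label{eq:ass}
\|X(f*\psi_\delta)\|_{L^{q_0}_\omega(L^{r_0}_y)}\le C_\ep\delta^{-\ep}\|f\|_{L^{p_0}(\R^n)}
\end{equation}
for all $0<\delta<1$ and all $f$ supported in the unit ball.
\end{assumption}

\begin{theorem}[Scale-invariant estimate]\label{thm:main}
Let $2<p_0\le n$, and suppose that Assumption \ref{ass} holds. Then, for every $1\le p<p_0$,
\[
\|Xf\|_{L^q_\omega(L^r_y)}\le C_p\|f\|_{L^p(\R^n)}\qquad\text{for all }f\in L^p(\R^n).
\]
\end{theorem}

The condition $p_0>2$ costs nothing, since smaller exponents are covered by \cite{Drury,Christ}.

\begin{remark}[Comparison with related results]\label{rem:comparison}
\L aba and Tao \cite{LT} extended \eqref{eq:Wolff} to higher dimensions, with $p=(n+2)/2$ and a fixed positive loss of derivatives when $n\ge4$.
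Using the arithmetic method of Katz and Tao \cite{KatzTao}, R.~Oberlin \cite{ROberlin} proved local restricted weak type estimates in dimensions $n\ge4$, which reach the point $p=(4n+3)/7$ of the critical line when $n\ge6$.
Theorem \ref{thm:main} differs from these results and from \eqref{eq:Wolff} in that its conclusion is global, of strong type, and free of loss.
Its proof also upgrades restricted weak type estimates to strong type below their exponent; see Remark \ref{rem:rwt}.
\end{remark}

\subsection{Consequences}
The first consequence is that Conjecture \ref{conj} contains no difficulty beyond the Kakeya problem.

\begin{corollary}\label{cor:equiv}
In each dimension $n\ge3$, Conjecture \ref{conj} is equivalent to the Kakeya maximal conjecture \eqref{eq:Kakeya}.
\end{corollary}

The second consequence concerns $\R^3$.
A recent preprint of OpenAI \cite{OpenAI} establishes Sogge's local smoothing conjecture in three space dimensions, that is,
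\begin{equation}\label{eq:LS}
\|e^{it\sqrt{-\Delta}}f\|_{L^3(\R^3\times[1,2])}\le C_\ep\|f\|_{W^{\ep,3}(\R^3)}\qquad\text{for every }\ep>0.
\end{equation}

\begin{corollary}\label{cor:3D}
Let $n=3$, $q=2p'$, and $r'=2p'/3$.
\begin{enumerate}[$(i)$]
\item The estimate \eqref{eq:X} holds for $1\le p<5/2$.
\item Given \eqref{eq:LS}, it holds for $1\le p<3$. That is, Conjecture \ref{conj} is true in $\R^3$.
\end{enumerate}
\end{corollary}

Part $(i)$ uses only the published estimate \eqref{eq:Wolff}.
Part $(ii)$ is the one place where we rely on \cite{OpenAI}, whose theorem we quote without reproving it.
Figure \ref{fig} shows the ranges.
We do not prove Conjecture \ref{conj} for $n\ge4$; there we only reduce it to \eqref{eq:Kakeya}.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[x=8cm,y=4cm]
\draw[->] (0,0)--(1.12,0) node[below]{$1/p$};
\draw[->] (0,0)--(0,1.12) node[left]{$1/r$};
\draw (1,1)--(0.5,0.25);
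\draw[very thick] (0.5,0.25)--(0.3333,0);
\draw[densely dotted] (1,1)--(1,0) node[below]{$1$};
\draw[densely dotted] (1,1)--(0,1) node[left]{$1$};
\draw[densely dotted] (0.5,0.25)--(0.5,0) node[below]{$\frac12$};
\draw[densely dotted] (0.4,0.1)--(0.4,0) node[below]{$\frac25$};
\fill (1,1) circle (1.6pt) node[above right]{$B$};
\fill (0.5,0.25) circle (1.6pt) node[above left]{$A$};
\fill (0.4,0.1) circle (1.6pt) node[above left]{$W$};
\draw[fill=white] (0.3333,0) circle (1.6pt);
\node[above left] at (0.3333,0) {$K$};
\node[below] at (0.3333,0) {$\frac13$};
\end{tikzpicture}
\caption{The critical line for $n=3$. Drury and Christ proved the segment $[B,A]$. Corollary \ref{cor:3D} gives $(A,W)$ in part $(i)$ and $[W,K)$ in part $(ii)$.}
\label{fig}
\end{figure}

By duality, we also obtain Strichartz estimates for the density of solutions to $\partial_tf+v\cdot\nabla_xf=0$, with data in a mixed-norm space.

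\begin{corollary}\label{cor:transport}
Let $5/3<s<\infty$, $1/a=1-1/(2s)$, and $1/b=3/(2s)$. Then
\[
\bigg\|\int_{\R^2}f_0(x-tv,v)\,dv\bigg\|_{L^s_{t,x}(\R\times\R^2)}\ls\|f_0\|_{L^a_v(\R^2;L^b_x(\R^2))}.
\]
Given \eqref{eq:LS}, the same is true for $3/2<s<\infty$.
\end{corollary}

The results of \cite{Drury,Christ} correspond to $s\ge2$.

\subsection{Review of other related works}
Our method comes from Hadama and Toyoshima \cite{HT}.
They introduced a near-far decomposition to prove the endpoint orthonormal Strichartz estimate, and deduced an endpoint estimate for the transport equation with data in an unmixed Lorentz space.
Hadama \cite{Hadama} then used the decomposition to reprove the theorem of Keel and Tao \cite{KT}.

Several steps below have older counterparts.
Reducing a global estimate to well-separated pieces of controlled size is the principle behind Tao's $\ep$-removal lemma for Fourier restriction \cite{Tao}.
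Our localization along lines plays the role of Wolff's two-ends reduction \cite{Wolff95}.
Our localization in the directions is related to the bilinear reduction of Tao, Vargas, and Vega \cite{TVV}, with boxes of arbitrary eccentricity in place of caps.
Rescaling convex sets is also central in the work of Wang and Zahl \cite{WZ}.

Lemma \ref{lem:box} is a sublevel set estimate for determinants of the kind proved by D.~Oberlin \cite{DOberlin} and Gressman \cite{Gressman}.
Lemma \ref{lem:cover} is a region-growing argument, as in the sparse covers of Awerbuch and Peleg \cite{AP}.
Finally, the passage from sets to functions uses the atomic summation of \cite{KT} and an almost orthogonality argument in the spirit of Christ's extrapolation method; see Dendrinos and Stovall \cite{DS} for a mixed-norm version of the latter.

\section{Key ideas}\label{sec:ideas}
We first recall the scheme of \cite{HT}.
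To count the eigenvalues of size $\lambda$ of a weighted $TT^*$ operator, one cuts its kernel into a near part and a far part, at a distance that depends on $\lambda$ and on the size of the weight.
A local estimate controls the near part, and the dispersive estimate controls the far part.
One of the two is absorbed by the lower bound that $\lambda$ provides, and a scale chosen by near-maximality keeps the larger scales under control.
We apply this scheme to incidences between points and lines.
In \cite{HT} the near part is absorbed. Here we absorb the far part, so that what remains is localized.

Let $E$ be a set of points. Let $F$ be a set of lines with directions in $\Om$, such that the lines in any one direction have measure at most $m$.
Let $I$ be the measure of the set of incidences. We shall see that the desired bound for $I$ takes the form
\[
\eta\ls\ka^{-1/p'},\qquad\text{where}\quad \eta=\frac{I}{|E||\Om|}\le1,\quad \ka=\frac{|E||\Om|^{1/d}}{m^{n/d}}.
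\]
Both $\eta$ and $\ka$ are affine invariants, and only the case $\ka\ge1$, $\eta\ge\ka^{-1}$ needs attention.
Because $p<p_0$, we can afford a loss $\ka^\ep$ at the exponent $p_0$.
The task is therefore to find coordinates in which Assumption \ref{ass} is needed only with $\delta\ge\ka^{-C}$.

We use the near-far decomposition twice.
First, we split the pairs of points on a common line according to their separation.
The far pairs obey the dispersive estimate for free transport and are absorbed. A fixed proportion of the incidences on each line then lies in one interval of controlled length.
Second, we split the $n$-tuples of lines through a common point according to the determinant of their directions.
The far tuples obey the Loomis--Whitney inequality and are absorbed. A fixed proportion of the directions at each point then lies in one box of controlled volume.

An interval and a box together determine affine coordinates, in which we apply Assumption \ref{ass} to the low frequencies and $L^2$ smoothing to the high frequencies.
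However, the box varies from point to point, and a power of $\ka$ is too much to lose in summing over the boxes.
We enlarge each box to a good scale, selected as the spectral scale is in \cite{HT}. The enlarged boxes can be grouped with total overlap $\ka^\ep$.

This proves the estimate for indicator functions. Two further summations give it for general functions.

\section{Preliminaries}
\subsection{Notation and definitions}
We write points of $\R^n$ as $z=(t,y)\in\R\times\R^d$, and identify $(v,x)\in\R^d\times\R^d$ with the line $\{(t,x+tv):t\in\R\}$. Set
\[
Tf(v,x):=\int_\R f(t,x+tv)\,dt,\qquad T^*g(t,y):=\int_{\R^d}g(v,y-tv)\,dv,
\]
and let $\|\cdot\|_{q,r}$ be the norm of $L^q_v(\R^d;L^r_x(\R^d))$.
Put $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\omega=(1,v)/\langle v\rangle$. Then $d\omega=\langle v\rangle^{-n}dv$ and
$\|Xf(\omega,\cdot)\|_r=\langle v\rangle^{1/r'}\|Tf(v,\cdot)\|_r$.
Since $q/r'=n$ for $p>1$,
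\begin{equation}\label{eq:XT}
\|Xf\|_{L^q_\omega(L^r_y)}=2^{1/q}\|Tf\|_{q,r}.
\end{equation}
Hence we may work with $T$.

\begin{definition}[Configuration]
A configuration $(E,F,\Om,m)$ consists of bounded Borel sets $E\subset\R^n$, $\Om\subset\R^d$, $F\subset\Om\times\R^d$ and a number $m>0$ such that $|\{x:(v,x)\in F\}|\le m$ for every $v$. Its incidence set is
\[
\cI:=\{(t,v,x):(v,x)\in F,\ (t,x+tv)\in E\}.
\]
\end{definition}

We write $I:=|\cI|=\int_FT\one_E$.
The set $\cI$ has two fibrations. Its fibre over a \emph{line} $(v,x)\in F$ is a set of times.
After the measure-preserving change of variables $y=x+tv$, its fibre over a \emph{point} $(t,y)\in E$ is a subset of $\Om$. In particular, $I\le|E||\Om|$.
When $I>0$, define
\[
\lambda:=\frac{I}{m|\Om|},\qquad \eta:=\frac{I}{|E||\Om|},\qquad \ka:=\frac{|E||\Om|^{1/d}}{m^{n/d}}.
\]
By \eqref{eq:line},
\begin{equation}\label{eq:Phi}
\Phi_p:=\frac{I}{|E|^{1/p}|\Om|^{1/q'}m^{1/r'}}=\eta\,\ka^{1/p'}.
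\end{equation}

A \emph{box} in $\R^k$ is a closed rectangular parallelepiped with arbitrary orientation and side lengths. For a box $K$, we write $\rho K$ for its dilate by $\rho$ about its centre.
For $w_0,\dots,w_k\in\R^k$, put
\[
\Delta(w_0,\dots,w_k):=|\det(w_1-w_0,\dots,w_k-w_0)|.
\]
This is a symmetric function of $w_0,\dots,w_k$.

\subsection{Basic lemmas on boxes}
The first lemma says that small determinants come from concentration in a box.

\begin{lemma}\label{lem:box}
Let $A\subset\R^k$ have finite measure, $w_0\in\R^k$, and $D>0$. Then
\[
\big|\{(w_1,\dots,w_k)\in A^k:\Delta(w_0,\dots,w_k)\le D\}\big|\le k!\,|A|^{k-1}\sup_K|A\cap K|,
\]
where $K$ ranges over the boxes of volume $2^kD$. Consequently, for $k=d\ge2$,
\begin{equation}\label{eq:negative}
\int_{A^d}\Delta(w_0,\dots,w_d)^{-1/d}\,dw_1\cdots dw_d\ls|A|^{d-1/d}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $w_0=0$ and that $w_1,\dots,w_k$ are linearly independent.
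Let $V_j$ be the span of $w_1,\dots,w_j$, with $V_0=\{0\}$, and let $h_j=\operatorname{dist}(w_j,V_{j-1})$. Then $\Delta=h_1\cdots h_k$.
Every tuple can be permuted so that $\operatorname{dist}(w_i,V_{j-1})\le h_j$ whenever $i>j$. At the cost of a factor $k!$, we count only such tuples.

Fix $w_1,\dots,w_{k-1}$, and choose an orthonormal basis $e_1,\dots,e_k$ such that $e_1,\dots,e_j$ span $V_j$ for $j<k$. Then
\[
|w_k\cdot e_j|\le h_j\quad(j<k),\qquad |w_k\cdot e_k|\le\frac{D}{h_1\cdots h_{k-1}}.
\]
Thus $w_k$ lies in a fixed box of volume $2^kD$, which proves the first claim.
For $k=d$, the sublevel set therefore has measure $\ls\min(|A|^d,D|A|^{d-1})$. Since $1/d<1$, summing over dyadic $D$ gives \eqref{eq:negative}.
\end{proof}

\begin{lemma}\label{lem:nested}
Let $K,K'\subset\R^d$ be boxes with $|K\cap K'|\ge\theta|K'|$, where $0<\theta\le1$. Then $K'\subset3d\theta^{-1}K$.
\end{lemma}

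\begin{proof}
After an affine map, $K'=[-1,1]^d$ and $K=\{w:|\xi_j\cdot(w-c)|\le1,\ 1\le j\le d\}$.
The slab $\{|\xi_j\cdot(w-c)|\le1\}$ meets $K'$ in a set of measure at most $2^d/\|\xi_j\|_\infty$. Hence $\|\xi_j\|_\infty\le1/\theta$.
Choose $w_0\in K\cap K'$. For $w\in K'$,
\[
|\xi_j\cdot(w-c)|\le1+|\xi_j\cdot(w-w_0)|\le1+2d/\theta\le3d/\theta.\qedhere
\]
\end{proof}

The next lemma contains the choice of a good scale. What matters is that the overlap $R^{1/N}$ is an arbitrarily small power of $R$, while the volumes remain polynomial in $R$.

\begin{lemma}\label{lem:cover}
For every integer $N\ge1$ there is $A_N=A_N(d)>0$ with the following property.
Let $R\ge2$, let $\Om\subset\R^d$ satisfy $0<|\Om|<\infty$, and let $\cK$ be a family of boxes such that
\[
|K|\le R|\Om|,\qquad|\Om\cap K|\ge R^{-1}|\Om|\qquad(K\in\cK).
\]
Then there are finitely many boxes $P_i$ such that every $K\in\cK$ is contained in some $P_i$, and
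\begin{equation}\label{eq:cover}
|P_i|\le R^{A_N}|\Om|,\qquad\sum_i|\Om\cap P_i|\le2NR^{1/N}|\Om|.
\end{equation}
\end{lemma}

\begin{proof}
Set $\rho_0=1$ and $\rho_{j+1}=6dR^3\rho_j^{d+1}$. Since $R\ge2$, we have $\rho_N^dR\le R^{A_N}$ for a suitable $A_N$.
For $K\in\cK$, let $j(K)$ be the smallest $j\in\{0,\dots,N\}$ that maximizes $R^{-j/N}|\Om\cap\rho_jK|$.
The value at $j=N$ is at most $R^{-1}|\Om|$, which is at most the value at $j=0$. Hence $j(K)<N$, and
\begin{equation}\label{eq:good}
|\Om\cap\rho_{j+1}K|\le R^{1/N}|\Om\cap\rho_jK|\qquad\text{for }j=j(K).
\end{equation}

Fix $j<N$. Suppose that $K_1,\dots,K_M\in\cK$ satisfy $j(K_i)=j$ and
\begin{equation}\label{eq:separated}
|\Om\cap\rho_jK_i\cap\rho_jK_{i'}|\le\tfrac12R^{-2}|\Om|\qquad(i\ne i').
\end{equation}
Put $S=\sum_i|\Om\cap\rho_jK_i|$, so that $S\ge MR^{-1}|\Om|$. By the Cauchy--Schwarz inequality,
\[
S^2\le|\Om|\int_\Om\Big(\sum_i\one_{\rho_jK_i}\Big)^2\le|\Om|S+\tfrac12M^2R^{-2}|\Om|^2\le|\Om|S+\tfrac12S^2 .
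\]
Thus $S\le2|\Om|$ and $M\le2R$. In particular, we may take $K_1,\dots,K_M$ to be a maximal family satisfying \eqref{eq:separated}.
If $K$ is any other box with $j(K)=j$, then for some $i$,
\[
|\rho_jK\cap\rho_jK_i|\ge\tfrac12R^{-2}|\Om|\ge\tfrac12R^{-3}\rho_j^{-d}|\rho_jK|.
\]
Lemma \ref{lem:nested} gives $K\subset\rho_jK\subset\rho_{j+1}K_i$.
By \eqref{eq:good}, we also have $\sum_i|\Om\cap\rho_{j+1}K_i|\le2R^{1/N}|\Om|$.
The boxes $\rho_{j+1}K_i$, collected over $0\le j<N$, have the required properties.
\end{proof}

\section{The near-far decomposition}\label{sec:nearfar}
We state the decomposition for a general fibred set, so that it applies to both fibrations of $\cI$.
Let $Z$ be a Borel subset of a Euclidean space, and let $\cJ\subset Z\times\R^k$ be a bounded Borel set with fibres $\cJ_z$.
For $D>0$, write
\[
|\cJ_z|^{k+1}=\SN_D(z)+\SF_D(z).
\]
Here the near part $\SN_D(z)$ is the measure of the set of tuples in $\cJ_z^{k+1}$ with $\Delta\le D$, and the far part $\SF_D(z)$ is the measure of the set of those with $\Delta>D$.

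\begin{lemma}[Absorption of the far part]\label{lem:absorb}
Suppose that $|Z|\le S<\infty$ and $h:=|\cJ|/S>0$. Suppose also that
\begin{equation}\label{eq:farsmall}
\int_Z\SF_D(z)\,dz\le2^{-k-2}h^k|\cJ|.
\end{equation}
Then there is a Borel set $\cJ'\subset\cJ$ with $|\cJ'|\ge|\cJ|/(16\,k!)$ such that every non-empty fibre $\cJ'_z$ has measure at least $h/(16\,k!)$ and lies in a box $K_z$ of volume $2^kD$.
The map $z\mapsto K_z$ is Borel and takes countably many values.
\end{lemma}

\begin{proof}
Let $b(z)=\sup_K|\cJ_z\cap K|$, where $K$ ranges over the boxes of volume $2^kD$.
By continuity in $K$, we may restrict the supremum to a fixed dense sequence of such boxes. Hence $b$ is Borel.
Lemma \ref{lem:box} gives $\SN_D(z)\le k!\,|\cJ_z|^kb(z)$.
Dividing the decomposition by $|\cJ_z|^k$ when $|\cJ_z|>h/2$, we find that for every $z$,
\[
|\cJ_z|\le\frac h2+k!\,b(z)+\Big(\frac2h\Big)^k\SF_D(z).
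\]
After integration over $Z$, the first and third terms on the right contribute at most $|\cJ|/2$ and $|\cJ|/4$. Thus $\int_Zb\ge|\cJ|/(4\,k!)$.

Let $Z'=\{b\ge h/(8\,k!)\}$. Then $\int_{Z'}b\ge|\cJ|/(8\,k!)$.
For $z\in Z'$, let $K_z$ be the first box of the sequence with $|\cJ_z\cap K_z|\ge b(z)/2$.
The set $\cJ'=\{(z,w)\in\cJ:z\in Z',\ w\in K_z\}$ has the required properties.
\end{proof}

\subsection{Far part}
Neither of the two far estimates uses Assumption \ref{ass}.
The first is the classical counterpart of the Hilbert--Schmidt bound in \cite{HT}.

\begin{lemma}[Far pairs on a line]\label{lem:farline}
For every Borel set $E\subset\R^n$ and every $L>0$,
\[
\int_{\R^{2d}}\iint_{|t-s|>L}\one_E(t,x+tv)\one_E(s,x+sv)\,dt\,ds\,dx\,dv\le L^{-d}|E|^2 .
\]
\end{lemma}

\begin{proof}
For fixed $t\ne s$, the map $(v,x)\mapsto(x+tv,x+sv)$ has Jacobian $|t-s|^d$.
The left-hand side therefore equals $\iint_{|t-s|>L}|t-s|^{-d}|E_t||E_s|\,dt\,ds$, where $E_t=\{y:(t,y)\in E\}$.
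\end{proof}

The second uses the Loomis--Whitney inequality \cite{LW}: for non-negative functions $G_0,\dots,G_d$ on $\R^d$,
\[
\int_{\R^{d+1}}\prod_{i=0}^dG_i\big((s_j)_{j\ne i}\big)\,ds\le\prod_{i=0}^d\|G_i\|_{L^d}.
\]

\begin{lemma}[Far tuples through a point]\label{lem:farpoint}
Let $v_0,\dots,v_d\in\R^d$ with $\Delta=\Delta(v_0,\dots,v_d)>0$, and let $g_0,\dots,g_d\ge0$. Then
\begin{equation}\label{eq:LW}
\int_{\R^n}\prod_{i=0}^dg_i(y-tv_i)\,dt\,dy\le\Delta^{-1/d}\prod_{i=0}^d\|g_i\|_{L^d(\R^d)}.
\end{equation}
In particular, let $\cJ$ be a Borel subset of the incidence set of a configuration $(E,F,\Om,m)$, fibred over the points. Then
\begin{equation}\label{eq:farpoint}
\int_E\SF_D(z)\,dz\le D^{-1/d}|\Om|^nm^{n/d}.
\end{equation}
\end{lemma}

\begin{proof}
Write $(t,y)=\sum_js_j(1,v_j)$, so that $dt\,dy=\Delta\,ds$ and $y-tv_i=\sum_{j\ne i}s_j(v_j-v_i)$.
The map $(s_j)_{j\ne i}\mapsto y-tv_i$ also has Jacobian $\Delta$.
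The Loomis--Whitney inequality gives \eqref{eq:LW} with the constant $\Delta\cdot\Delta^{-n/d}=\Delta^{-1/d}$.
For \eqref{eq:farpoint}, take $g_i=\one_F(v_i,\cdot)$ and integrate over the tuples in $\Om^n$ with $\Delta>D$.
\end{proof}

\subsection{Near part}
The next lemma is the only place where Assumption \ref{ass} enters.

\begin{lemma}[Near part estimate]\label{lem:near}
Suppose that Assumption \ref{ass} holds. Let $(E,F,\Om,m)$ be a configuration such that $\Om$ is contained in a box $P$.
Let $\cJ$ be a Borel subset of its incidence set whose fibre over each line lies in an interval of length $2L$.
Then, for all $\ep>0$ and $0<\delta<1$,
\begin{equation}\label{eq:near}
|\cJ|\le C_\ep\delta^{-\ep}|E|^{1/p_0}|\Om|^{1/q_0'}m^{1/r_0'}+C\big(\delta L|P|\,|E|\,|\Om|\,m\big)^{1/2}.
\end{equation}
The constants do not depend on $L$, $P$, $\delta$, or the configuration.
\end{lemma}

\begin{proof}
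\emph{Step 1: rescaling.}
Write $P=u+A[-1,1]^d$ and $J=|\det A|$. Substitute
\[
t=Lt',\qquad v=Av'+u,\qquad x=LAx'.
\]
Then $x+tv=L\big(A(x'+t'v')+t'u\big)$.
Let $E'$ be the preimage of $E$ under $(t',y')\mapsto(Lt',L(Ay'+t'u))$.
We obtain a configuration $(E',F',\Om',m')$ with $\Om'\subset[-1,1]^d$, and a subset $\cJ'$ of its incidence set, such that
\[
|\cJ|=L^nJ^2|\cJ'|,\qquad|E|=L^nJ|E'|,\qquad|\Om|=J|\Om'|,\qquad m=L^dJm'.
\]
By \eqref{eq:line}, all three terms in \eqref{eq:near} scale by the factor $L^nJ^2$.
We may therefore assume that $L=1$ and $P=[-1,1]^d$.

\emph{Step 2: one ball.}
For $a\in\Z^n$, let $E_a$ be the part of $E$ within distance $3\sqrt n$ of $a$. Write
\[
T\one_{E_a}=u_a+w_a,\qquad u_a:=T(\one_{E_a}*\psi_\delta).
\]
Split $E_a$ into boundedly many pieces contained in unit balls. Assumption \ref{ass}, translation invariance, and \eqref{eq:XT} give
\begin{equation}\label{eq:low}
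\|u_a\|_{q_0,r_0}\le C_\ep\delta^{-\ep}|E_a|^{1/p_0}.
\end{equation}
The Fourier transform of $Tf(v,\cdot)$ at $\xi$ is $\widehat f(-v\cdot\xi,\xi)$.
The image of Lebesgue measure on $P$ under $v\mapsto-v\cdot\xi$ has density $O(|\xi|^{-1})$ and is supported in $\{|\tau|\le\sqrt d\,|\xi|\}$. Hence
\[
\|Tf\|_{L^2(P\times\R^d)}^2\ls\int_{\R^n}|\widehat f(\zeta)|^2|\zeta|^{-1}d\zeta .
\]
Since $|1-\widehat{\psi_\delta}(\zeta)|^2\ls\min(1,\delta|\zeta|)^2\le\delta|\zeta|$, it follows that
\begin{equation}\label{eq:high}
\|w_a\|_{L^2(P\times\R^d)}^2\ls\delta|E_a|.
\end{equation}

\emph{Step 3: summation.}
Fix $(v,x)\in F$. The points $(t,x+tv)$ with $(t,v,x)\in\cJ$ form a subset of $E$ of diameter at most $2\sqrt n$, so they all lie in one $E_a$.
The fibre of $\cJ$ over $(v,x)$ therefore has measure at most
\[
\sup_aT\one_{E_a}(v,x)\le\Big(\sum_au_a(v,x)^{p_0}\Big)^{1/p_0}+\Big(\sum_a|w_a(v,x)|^2\Big)^{1/2}.
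\]
Integrate over $F$. Since $q_0,r_0\ge p_0$, the inequalities of H\"older and Minkowski give
\[
|\cJ|\le\Big(\sum_a\|u_a\|_{q_0,r_0}^{p_0}\Big)^{1/p_0}|\Om|^{1/q_0'}m^{1/r_0'}
+\Big(\sum_a\|w_a\|_{L^2(P\times\R^d)}^2\Big)^{1/2}(m|\Om|)^{1/2}.
\]
Now use \eqref{eq:low}, \eqref{eq:high}, and $\sum_a|E_a|\ls|E|$.
\end{proof}

\section{Proofs of the main theorem and corollaries}
We first combine the near and far estimates to count incidences.
We then pass from sets to functions, prove Theorem \ref{thm:main}, and deduce the corollaries.
In Sections \ref{sec:count}--\ref{sec:proof}, Assumption \ref{ass} is in force.

\subsection{Incidence count}\label{sec:count}

\begin{proposition}[Incidence count]\label{prop:count}
For every $1\le p<p_0$ and every configuration,
\begin{equation}\label{eq:count}
\int_FT\one_E\le C_p|E|^{1/p}|\Om|^{1/q'}m^{1/r'}.
\end{equation}
\end{proposition}

\begin{proof}
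We may assume $I>0$. By \eqref{eq:Phi} and $\eta\le1$, we have $\Phi_p\le1$ if $\ka\le1$ or $\eta\le\ka^{-1}$. So assume that
\begin{equation}\label{eq:regime}
\ka\ge1,\qquad\eta\ge\ka^{-1}.
\end{equation}
Since $\Phi_p=\Phi_{p_0}\ka^{1/p_0-1/p}$, it suffices to prove that
\begin{equation}\label{eq:goal}
\Phi_{p_0}\le C_\gamma\ka^\gamma\qquad\text{for every }\gamma>0.
\end{equation}

\emph{Step 1: localization along the lines.}
Fibre $\cI$ over $F$, and apply Lemma \ref{lem:absorb} with $k=1$, $S=m|\Om|$, and $h=\lambda$.
By Lemma \ref{lem:farline}, condition \eqref{eq:farsmall} holds with $D=L$ if we define
\[
L^d:=\frac{8|E|^2}{\lambda I}.
\]
Since $\lambda=\eta|E|/m$ and $I=\eta|E||\Om|$, we have $\lambda^nI/|E|^2=\eta^{n+1}\ka^d$. Hence, by \eqref{eq:regime},
\[
(L/\lambda)^d=8\eta^{-n-1}\ka^{-d}\le8\ka^2,\qquad\text{so}\qquad L\le3\ka\lambda .
\]
We obtain $\cI_1\subset\cI$ with $|\cI_1|\ge I/16$, whose fibre over each line lies in an interval of length $2L$.

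\emph{Step 2: localization in the directions.}
Now fibre $\cI_1$ over $E$, and apply Lemma \ref{lem:absorb} with $k=d$, $S=|E|$, and
\[
h=\frac{|\cI_1|}{|E|}\ge\frac{\eta|\Om|}{16}\ge\frac{|\Om|}{16\ka}.
\]
By \eqref{eq:farpoint}, condition \eqref{eq:farsmall} holds if we define
\[
D^{1/d}:=\frac{2^{d+2}|\Om|^nm^{n/d}}{h^n|E|}=2^{d+2}\Big(\frac{|\Om|}{h}\Big)^n\frac{|\Om|^{1/d}}{\ka}.
\]
Thus $D\ls\ka^{d^2}|\Om|$. We obtain $\cI_2\subset\cI_1$ with $|\cI_2|\ge I/(256\,d!)$.
Let $E_*$ be the set of points over which $\cI_2$ has a non-empty fibre. For $z\in E_*$, this fibre is a subset of $\Om$ of measure at least $h/(16\,d!)$, contained in a box $K_z$ of volume $2^dD$.

Set $R:=C_n\ka^{d^2}$, with $C_n\ge2$ large and depending only on $n$. Then
\begin{equation}\label{eq:R}
L\le R\lambda,\qquad\eta^{-1}\le R,\qquad|K_z|\le R|\Om|,\qquad|\Om\cap K_z|\ge R^{-1}|\Om|.
\end{equation}

\emph{Step 3: summation over the boxes.}
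Fix $N\ge1$, and apply Lemma \ref{lem:cover} to $\{K_z:z\in E_*\}$.
Let $E_i$ be the Borel set of $z\in E_*$ for which $i$ is the first index with $K_z\subset P_i$. Put $\Om_i=\Om\cap P_i$.
The part of $\cI_2$ over $E_i$ is contained in the incidence set of $(E_i,F\cap(P_i\times\R^d),\Om_i,m)$.
As a subset of $\cI_1$, it satisfies the hypothesis of Lemma \ref{lem:near}. Therefore
\begin{equation}\label{eq:sum}
I\ls C_\ep\delta^{-\ep}m^{1/r_0'}\sum_i|E_i|^{1/p_0}|\Om_i|^{1/q_0'}+\sum_i\big(\delta L|P_i||E_i||\Om_i|m\big)^{1/2}.
\end{equation}
The sets $E_i$ are disjoint, and $p_0'\ge q_0'$. H\"older's inequality and \eqref{eq:cover} give
\[
\sum_i|E_i|^{1/p_0}|\Om_i|^{1/q_0'}\le|E|^{1/p_0}\Big(\sum_i|\Om_i|\Big)^{1/q_0'}\le2NR^{1/N}|E|^{1/p_0}|\Om|^{1/q_0'}.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:cover}, the last sum in \eqref{eq:sum} is at most
\[
\big(2N\delta R^{A_N+1}\cdot Lm|\Om|\cdot|E||\Om|\big)^{1/2}\le\big(2N\delta R^{A_N+3}\big)^{1/2}I .
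\]
Here we used $Lm|\Om|\le RI$ and $|E||\Om|\le RI$, which follow from \eqref{eq:R}.
Choose $\delta=c_NR^{-A_N-3}$, with $c_N>0$ so small that this term is absorbed by the left-hand side of \eqref{eq:sum}. We conclude that
\[
\Phi_{p_0}\le C_{N,\ep}R^{1/N+\ep(A_N+3)}.
\]
Taking first $N$ large and then $\ep$ small proves \eqref{eq:goal}.
\end{proof}

By monotone convergence, \eqref{eq:count} remains true for unbounded sets.

\subsection{From sets to functions}\label{sec:functions}
We use the atomic decomposition of \cite{KT}.
Let $1\le s<\infty$, let $0\le\phi\in L^s$, and let $\phi^*$ be its decreasing rearrangement. Put $A_k=\{\phi>\phi^*(2^k)\}$ and $c_k=2^{k/s}\phi^*(2^{k-1})$. Then
\begin{equation}\label{eq:atoms}
\phi\le\sum_{k\in\Z}c_k2^{-k/s}\one_{A_k}\ \text{ a.e.},\qquad|A_k|\le2^k,\qquad\sum_kc_k^s\le4\|\phi\|_s^s .
\end{equation}

We first keep the set of directions fixed.

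\begin{lemma}\label{lem:fixed}
Let $1<p<p_0$. Let $g\ge0$ be supported in $\Om\times\R^d$, with $\|g\|_{\infty,r'}\le1$. Then
\[
\|T^*g\|_{p'}\le C_p|\Om|^{1/q'}.
\]
\end{lemma}

\begin{proof}
We may assume $0<|\Om|<\infty$. Let $f\ge0$ and $\|f\|_p=1$.
Apply \eqref{eq:atoms} to $f$, and to $g(v,\cdot)$ for each $v$. This gives
\[
f\le\sum_kc_k2^{-k/p}\one_{E_k},\qquad g(v,x)\le\sum_lb_l(v)2^{-l/r'}\one_{F_l}(v,x).
\]
Here $|E_k|\le2^k$, every slice of $F_l$ has measure at most $2^l$, and $b_l$ is supported in $\Om$.
Moreover, $\sum_kc_k^p\ls1$ and $\sum_lb_l(v)^{r'}\ls1$. Since $p'\ge r'$,
\begin{equation}\label{eq:bl}
\sum_l\|b_l\|_{p'}^{p'}\ls|\Om|.
\end{equation}

Define $p_\pm$ by $1/p_\pm'=1/p'\pm\sigma$. Since $q>p$, we can take $\sigma>0$ so small that $1<p_\pm<p_0$ and $q_\pm'<p'$.
Apply \eqref{eq:count} at $p_\pm$ to the lines of $F_l$ with $b_l(v)>\tau$, and integrate in $\tau$. We get
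\begin{align*}
\int b_l(v)\one_{F_l}T\one_{E_k}\,dv\,dx
&\ls2^{k/p_\pm}2^{l/r_\pm'}\int_0^\infty|\{b_l>\tau\}|^{1/q_\pm'}d\tau\\
&\ls2^{k/p_\pm}2^{l/r_\pm'}|\Om|^{1/q_\pm'-1/p'}\|b_l\|_{p'},
\end{align*}
where we used $|\{b_l>\tau\}|\le\min(|\Om|,\tau^{-p'}\|b_l\|_{p'}^{p'})$.
Put $\ka_{k,l}=2^k|\Om|^{1/d}2^{-ln/d}$. Using \eqref{eq:line} and the better of the two signs, we obtain
\[
\int g\,Tf\ls|\Om|^{1/q'-1/p'}\sum_{k,l}\min(\ka_{k,l},\ka_{k,l}^{-1})^\sigma\,c_k\|b_l\|_{p'}.
\]
The matrix $\min(\ka_{k,l},\ka_{k,l}^{-1})^\sigma$ has row and column sums bounded independently of $|\Om|$.
By Schur's test and \eqref{eq:bl}, the last sum is $\ls|\Om|^{1/p'}$. The lemma follows by duality.
\end{proof}

Next, we show that direction sets of very different measure interact weakly.

\begin{lemma}\label{lem:gain}
Let $2\le p<p_0$. There is $\gamma>0$ with the following property.
For $i=1,2$, let $g_i\ge0$ be supported in $\Om_i\times\R^d$, with $\|g_i\|_{\infty,r'}\le1$ and $|\Om_i|\le M_i$, where $0<M_2\le M_1$.
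Then the functions $U_i=M_i^{-1/q'}T^*g_i$ satisfy
\[
\|U_1U_2\|_{p'/2}\le C_p(M_2/M_1)^\gamma .
\]
\end{lemma}

\begin{proof}
Let $p_1=n/d$, so that $p_1<p$, $p_1'=n$, $r_1'=d$, and $1/q_1'=1-1/(dn)$.
Choose $p_2\in(p,p_0)$ and $\theta\in(0,1)$ with $1/p=\theta/p_1+(1-\theta)/p_2$. The same relation holds for the exponents $p'$, $q'$, and $r'$. Set
\[
u_i=M_i^{-1/q_1'}T^*\big(g_i^{r'/r_1'}\big),\qquad w_i=M_i^{-1/q_2'}T^*\big(g_i^{r'/r_2'}\big).
\]
H\"older's inequality in $v$ gives $U_i\le u_i^\theta w_i^{1-\theta}$, and Lemma \ref{lem:fixed} gives $\|w_i\|_{p_2'}\ls1$.

Expand $u_1^du_2$ as an integral over $v_0\in\Om_2$ and $v_1,\dots,v_d\in\Om_1$. By \eqref{eq:LW} and \eqref{eq:negative},
\[
\int u_1^du_2\le\big(M_1^dM_2\big)^{-1+\frac1{dn}}\int_{\Om_2\times\Om_1^d}\Delta(v_0,\dots,v_d)^{-1/d}\ls\Big(\frac{M_2}{M_1}\Big)^{\frac1{dn}}.
\]
The same calculation with equal indices gives $\|u_i\|_n\ls1$. Since $\min(u_1,u_2)^n\le u_1^du_2$,
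\[
\|u_1u_2\|_{n/2}\le\|\min(u_1,u_2)\|_n\|\max(u_1,u_2)\|_n\ls(M_2/M_1)^{1/(dn^2)}.
\]
Finally, $\|U_1U_2\|_{p'/2}\le\|u_1u_2\|_{n/2}^\theta\|w_1w_2\|_{p_2'/2}^{1-\theta}$. This proves the lemma with $\gamma=\theta/(dn^2)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
First let $2\le p<p_0$. By \eqref{eq:XT} and duality, it suffices to show that $\|T^*g\|_{p'}\ls1$ whenever $g\ge0$ and $\|g\|_{q',r'}=1$.
Apply \eqref{eq:atoms} to $G(v)=\|g(v,\cdot)\|_{r'}$. We get
\[
G\le\sum_kc_k2^{-k/q'}\one_{\Om_k},\qquad|\Om_k|\le2^k,\qquad\sum_kc_k^{q'}\le4 .
\]
Put $g_k=\one_{\Om_k}g/G$ and $U_k=2^{-k/q'}T^*g_k$, so that $T^*g\le\sum_kc_kU_k$.
Since $p'/2\le1$, Lemma \ref{lem:gain} gives
\[
\|T^*g\|_{p'}^{p'}\le\sum_{k,l}(c_kc_l)^{p'/2}\|U_kU_l\|_{p'/2}^{p'/2}
\ls\sum_{k,l}(c_kc_l)^{p'/2}2^{-\gamma p'|k-l|/2}\ls\sum_kc_k^{p'}.
\]
The last sum is bounded because $p'\ge q'$.

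For $1\le p<2$, interpolate the case $p=2$ with the trivial bound $\|Tf\|_{\infty,1}\le\|f\|_1$, using the Riesz--Thorin theorem for mixed norms \cite{BP}. \qed

\begin{remark}\label{rem:rwt}
Sections \ref{sec:functions} and \ref{sec:proof} use Assumption \ref{ass} only through \eqref{eq:count}.
Suppose instead that a local restricted weak type estimate holds at a point $p_0>2$ of the critical line.
Every configuration can be moved into a given ball by an affine change of variables, so $\Phi_{p_0}\ls1$. Then \eqref{eq:Phi} gives \eqref{eq:count} for $p<p_0$.
Hence the conclusion of Theorem \ref{thm:main} holds in this case too. This applies to the estimate of \cite{ROberlin} recalled in Remark \ref{rem:comparison}.
\end{remark}

\subsection{Proof of Corollary \ref{cor:equiv}}
Assume \eqref{eq:Kakeya}, and let $f$ be supported in the unit ball.
The quantity $|X(f*\psi_\delta)(\omega,y)|$ is at most $C\delta^{-d}$ times the integral of $|f|$ over the $\delta$-neighbourhood of the line $y+\R\omega$.
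Boundedly many unit tubes cover the relevant part of this neighbourhood, so
\[
\sup_y|X(f*\psi_\delta)(\omega,y)|\ls f_\delta^*(\omega).
\]
This is Assumption \ref{ass} with $p_0=q_0=n$ and $r_0=\infty$. Theorem \ref{thm:main} now gives Conjecture \ref{conj}.

The converse is standard. Assume Conjecture \ref{conj}, and let $p<n$.
The integral of $|f|$ over a tube in the direction $\omega$ is at most the integral of $X|f|(\omega,\cdot)$ over a disc of radius $\delta$. By H\"older's inequality,
\[
f_\delta^*(\omega)\ls\delta^{-d/r}\big\|X|f|(\omega,\cdot)\big\|_r .
\]
Since $d/r=n/p-1$ and $q\ge p$, we get $\|f_\delta^*\|_p\ls\delta^{1-n/p}\|f\|_p$.
Interpolation with the trivial $L^\infty$ bound gives $\|f_\delta^*\|_n\ls\delta^{-(n-p)/n}\|f\|_n$. Taking $p$ close to $n$ proves \eqref{eq:Kakeya}. \qed

\subsection{Proofs of Corollaries \ref{cor:3D} and \ref{cor:transport}}
Let $n=3$ and $p_0=5/2$, so that $q_0=10/3$ and $r_0=10$.
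Choose a smooth function $\phi\ge\psi_1$ supported in the ball of radius $2$, and put $\phi_\delta=\delta^{-3}\phi(\cdot/\delta)$.
If $f$ is supported in the unit ball, then $|f*\psi_\delta|\le|f|*\phi_\delta$. The latter function is supported in the ball of radius $3$, and
\[
\big\||f|*\phi_\delta\big\|_{W^{\ep,5/2}}\ls\delta^{-\ep}\|f\|_{5/2}.
\]
After a fixed dilation, \eqref{eq:Wolff} therefore gives Assumption \ref{ass}. Theorem \ref{thm:main} proves Corollary \ref{cor:3D} $(i)$.

In each dimension, the local smoothing conjecture implies the Bochner--Riesz conjecture \cite{Sogge}, which implies the restriction conjecture \cite{Tao}, which implies the Kakeya maximal conjecture \cite{Bourgain}.
Thus \eqref{eq:LS} implies \eqref{eq:Kakeya} for $n=3$, and part $(ii)$ follows from Corollary \ref{cor:equiv}.

Finally, the density in Corollary \ref{cor:transport} is $T^*g$ with $g(v,x)=f_0(x,v)$.
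By \eqref{eq:XT}, the asserted estimate is the dual of Corollary \ref{cor:3D}, with $s=p'$, $a=q'$, and $b=r'$. \qed

\end{document}
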